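# Conservation Laws with Numerical Dispersion: Convergence of the Lax–Wendroff Scheme

Claude

*Autonomous unpublished manuscript*

*ABSTRACT.* We study conservative difference schemes for a genuinely nonlinear scalar conservation law. We prove that every smooth scheme which is dissipative of order at most four converges to the entropy solution, for all bounded measurable data of small oscillation. This includes the Lax–Wendroff scheme away from sonic points, with no limiter and no added viscosity. At sonic points the same conclusion holds once von Neumann's pseudo-viscosity is added. For Burgers' equation, this second result covers all bounded data under a CFL condition on the data alone. The main step is a maximum-norm bound that is uniform in the number of time steps. Such a bound is false for linear fluxes.

*Key words and phrases:* Lax–Wendroff scheme, dispersive difference schemes, pseudo-viscosity, shock waves, entropy solutions.

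## 1. Introduction

We consider the Cauchy problem
$$\partial_tu+\partial_xf(u)=0,\qquad u(x,0)=u_0(x),\qquad u_0\in L^\infty(\mathbb R),\tag{1.1}$$
and its approximation by an explicit conservative scheme
$$u_j^{n+1}=u_j^n-\sigma\,(g_j^n-g_{j-1}^n),\qquad g_j^n=g(u^n_{j-p},\dots,u^n_{j+p}),\qquad g(u,\dots,u)=f(u).\tag{1.2}$$
The mesh size $h$ tends to zero, and the time step is $\sigma h$ with $\sigma>0$ fixed. We let $u_j^0$ be the average of $u_0$ over $[jh,(j+1)h)$, and we write $u^h$ for the piecewise constant function with values $u_j^n$. The basic example is the flux of Lax and Wendroff [13],
$$g_j^{LW}=\frac{f(u_j)+f(u_{j+1})}2-\frac\sigma2\,f'\Big(\frac{u_j+u_{j+1}}2\Big)\big(f(u_{j+1})-f(u_j)\big).\tag{1.3}$$

Fix a state $u_*$. We always assume:

**(A₁)** The flux $f$ is smooth and $f''(u_*)\ne0$.

Let $\rho(\xi;u)$ be the amplification factor of (1.2) linearized at the constant state $u$. Our main hypothesis is dissipativity in the sense of Kreiss [11].

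**(A₂)** The function $g$ is smooth, and there is $c>0$ such that $|\rho(\xi;u)|\le1-c\,\xi^4$ for $|\xi|\le\pi$ and all $u$ near $u_*$.

For (1.3), and for its two-step versions due to Richtmyer and MacCormack,
$$|\rho|^2=1-4\nu^2(1-\nu^2)\sin^4(\xi/2),\qquad \nu=\sigma f'(u).$$
These schemes therefore satisfy (A₂) when $0<\sigma|f'(u_*)|<1$. The condition also holds for every smooth scheme that is dissipative of order two, whether monotone or not. At a sonic state we replace (A₂) by the following assumption, which involves the pseudo-viscosity of von Neumann and Richtmyer [18].

**(B)** $f'(u_*)=0$, and $g_j=g_j^{LW}-k\,|u_{j+1}-u_j|(u_{j+1}-u_j)$ with $k>|f''(u_*)|/12$.

LeFloch and Natalini [14] studied the model equation
$$\partial_tu+\partial_xf(u)=\varepsilon\,\partial_x\beta(\partial_xu)-\delta\,\partial_x^3u,$$
and proved convergence to the entropy solution when diffusion dominates dispersion. Their motivation was the use of pseudo-viscosity to stabilize schemes such as (1.3). Here we treat the schemes themselves. The unmodified scheme (1.3) lies outside the range of their theory. Its modified equation has a dispersion of size $h^2$ and no second-order diffusion, and its only damping is a fourth-order term of size $h^3$.

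Lax and Wendroff proved that a boundedly convergent sequence of solutions of (1.2) tends to a weak solution. Strang [21] proved convergence for smooth solutions. Discrete shock profiles and piecewise smooth solutions are studied in [20, 15, 6]. For general data there are two classical obstacles.

- Harten, Hyman and Lax [10] showed that (1.3) can produce an entropy-violating shock across a sonic point.
- Thomée [25] showed that, for a linear flux, (1.3) is unstable in the maximum norm.

The closest positive results are due to Majda and Osher [16] and to Chen and Liu [2]. Both add a nonlinear viscosity to the scheme. The first work establishes $L^2$ stability and an entropy inequality. The second proves convergence by $L^p$ estimates and compensated compactness, under a CFL restriction on the computed solution. See also [3] for schemes with corrected antidiffusive fluxes, and [23] for Burgers' equation with hyperviscosity, where a uniform bound is assumed. To our knowledge, convergence of the unmodified scheme for a general class of discontinuous data has remained open. We also know of no mesh-independent maximum-norm bound for either version.

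We prove that, under (A₁) and either (A₂) or (B), there are constants $A_0,C>0$ such that
$$\|u_0-u_*\|_{L^\infty}\le A\le A_0\quad\Longrightarrow\quad\sup_{j,n}|u_j^n-u_*|\le CA^{1/6},$$
and that $u^h$ then converges strongly to the entropy solution (Theorems 4.1 and 4.2). No regularity, decay or bound on the total variation is required of $u_0$, and the estimate holds for all times. For Burgers' equation with pseudo-viscosity, a scaling turns the smallness condition into a CFL condition.

The proof has three parts.

1. We construct one discrete entropy inequality. The entropy is $u^2/2$ plus gradient terms, chosen so that the cubic part of the entropy production cancels.
2. We weight the relative entropy by an exponential of the primitive of the solution. This gives an approximate minimum principle, and from it a Lipschitz bound for the primitive at large scales.
3. The same weighted inequality converts the large-scale bound into a pointwise one.

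Several ingredients come from earlier work. The form of the discrete entropy production is Tadmor's [22]. Correcting an entropy by gradient terms is familiar from Dubrovin's theory of Hamiltonian perturbations [5]. The quartic term that drives the weighted estimate is Tartar's div-curl expression [24], which was used quantitatively in [9, 8]. Its localization by means of the primitive is suggested by De Lellis, Otto and Westdickenberg [4]. Giacomelli and Otto [7] used the large-scale Burgers dynamics to bound solutions of a fourth-order equation.

## 2. Preliminaries

After translating $u$, changing its sign if necessary, and rescaling time, we may assume
$$u_*=0,\qquad f''(0)>0,\qquad\sigma=1.$$
Thus $f,g,k$ now stand for $\sigma f,\sigma g,\sigma k$.

### 2.1 Entropy solutions

Let $F'=f$, and set
$$Q(u,v)=\int_v^u(s-v)f'(s)\,ds,\qquad\Gamma(u,v)=(u-v)Q(u,v)-\tfrac12(u-v)^2\big(f(u)-f(v)\big).$$
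We have $\Gamma(u,v)=(u-v)\int_v^u\big(s-\frac{u+v}2\big)f'(s)\,ds$. On an interval where $f''>0$, it follows that
$$\Gamma(u,v)\ge\tfrac1{12}(\min f'')\,(u-v)^4.\tag{2.1}$$

We use the following theorem of Panov [19]; see also [4] and [1].

**Theorem 2.1.** *Let $u$ be a weak solution of $u_t+f(u)_x=0$ for $t>0$, with values in a compact interval on which $f''>0$. If $\partial_t(u^2/2)+\partial_xQ(u,0)\le0$ in the sense of distributions, then $u$ satisfies all of Kruzhkov's entropy inequalities.*

If also $u(\cdot,t)\to u_0$ essentially in $L^1_{loc}$ as $t\to0$, then $u$ is the unique entropy solution of (1.1) [12].

### 2.2 Local functions and summation by parts

For a sequence $u=(u_j)$, write
$$\Delta u_j=u_{j+1}-u_j,\qquad\delta_j=\Delta u_j,\qquad u_j^+=u_j-g_j+g_{j-1}.$$
Given a constant state $v$, put $w_j=u_j-v$ and $a=f'(v)$.

A *local function* is an expression $\Phi_j=\Phi(u_{j-q},\dots,u_{j+q})$ with $q$ fixed. We denote by
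$$\bar w_j,\qquad d_j,\qquad D_j$$
the maxima of $|w_i|$, $|\delta_i|$ and $|\Delta\delta_i|$ over a window of fixed size around $j$. The window may be enlarged from one formula to the next. This is harmless, because all our weights have bounded ratios $\omega_{j+1}/\omega_j$ and $\omega_j/\omega_{j+1}$. For instance, $\sum\omega_j\bar w_j^m\le C\sum\omega_j|w_j|^m$.

We write $\Phi\equiv\Psi$ if $\Phi_j+\chi_j-\chi_{j-1}=\Psi_j$ for some local function $\chi=O(d^2)$. We write $\Phi\preceq\Psi$ if the same holds with $\le$ in place of $=$. A local function that is $O(d^2)$ is equivalent to each of its translates.

The symbol $\mathcal L_j$ denotes any finite sum $\sum_i\zeta_i(u_j)(u_{j+i}-u_j)$ whose coefficients are bounded and Lipschitz, uniformly in $v$. In both of our cases $g$ is $C^{1,1}$, so
$$g_j=f(u_j)+\mathcal L_j+O(d_j^2).\tag{2.2}$$

**Lemma 2.2.** *Let $u$ and $v$ lie in a fixed bounded interval. For $m\in\{0,1,2\}$ and any summable sequence $\pi$,*
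$$\Big|\sum_j\pi_jw_j^m\mathcal L_j\Big|\le C\sum_j\Big(\bar w_j^{m+1}\max_{|i-j|\le q}|\Delta\pi_i|+|\pi_j|\,\bar w_j^{(m-1)_+}d_j^2\Big).$$

*Proof.* Let $\Theta(u)=\int_v^u(s-v)^m\zeta(s)\,ds=O(|u-v|^{m+1})$. Then
$$w_j^m\zeta(u_j)(u_{j+i}-u_j)=\Theta(u_{j+i})-\Theta(u_j)+O\big(\bar w_j^{(m-1)_+}d_j^2\big).$$
Multiply by $\pi_j$ and sum by parts. ∎

Finally, set $\psi_j^0=w_{j+1}g_j-F(u_{j+1})+F(v)$. A direct computation gives
$$\tfrac12(w_j^+)^2-\tfrac12w_j^2+\psi_j^0-\psi_{j-1}^0=r_j,\qquad r_j:=\tfrac12(g_j-g_{j-1})^2+g_j\delta_j-\Delta F(u)_j.\tag{2.3}$$
The production $r_j$ is independent of $v$ and is $O(d_j^2)$. Since $\psi^0_j=Q(u_{j+1},v)+w_{j+1}(g_j-f(u_{j+1}))$, we also have
$$\psi_j^0=Q(u_j,v)+w_j\mathcal L_j+O(d_j^2).\tag{2.4}$$

## 3. A Priori Estimates

We first isolate the property of the scheme that we need. Let $\mathcal D_j$ stand for either $(\Delta\delta_j)^2$ or $|\delta_j|^3$.

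**Property (E).** *The flux $g$ is $C^{1,1}$. There are constants $b\in(0,1]$ and $c_0,\lambda_1>0$, and a local function $e=O(d^2)$, such that $f''>0$ on $[-b,b]$ and the following hold whenever $|u_j|\le b$ for all $j$ and $|v|\le b$. First,*
$$r+e(u^+)-e(u)\preceq-c_0\mathcal D.\tag{3.1}$$
*Second, for every positive summable sequence $\omega$ with $|\Delta\log\omega|\le\lambda_1$,*
$$\sum\omega_j\big(\tfrac12w_j^2+e_j\big)\ge\tfrac14\sum\omega_jw_j^2.\tag{3.2}$$

**Proposition 3.1.** *Assumptions* (A₁) *and* (A₂) *imply* (E), *with $\mathcal D_j=(\Delta\delta_j)^2$.*

*Proof.* **Step 1: normal form.** Expand $r_j$ in the differences $\delta_{j+i}$, with coefficients depending on $u_j$. Every cubic monomial equals $\delta_j^3+O(d^2D)$. For the quadratic terms, use
$$\delta_{j+i}\delta_{j+l}=\tfrac12(\delta_{j+i}^2+\delta_{j+l}^2)+O(D^2),\qquad\zeta(u_j)\delta_{j+i}^2\equiv\zeta(u_{j-i})\delta_j^2,$$
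and expand $\zeta(u_{j-i})$ around $u_j$. We obtain smooth functions $\alpha,\beta$ such that
$$r_j\equiv\beta(u_j)\delta_j^2+\alpha(u_j)\delta_j^3+O(D^2+d^4).\tag{3.3}$$
Here and in Step 2 the remainders are smooth local functions.

**Step 2: removal of the cubic term.** Define
$$e_j=G(u_j)\delta_j^2+M(\Delta\delta_j)^2,\qquad G=\alpha/f''.$$
Summation by parts gives, for $|\Delta\log\omega|\le\lambda_1\le1$,
$$\sum\omega_j\delta_j^2\le C\sum\omega_j\big(|w_{j+1}||\Delta\delta_j|+\lambda_1\bar w_j^2\big).$$
Hence (3.2) holds if $M$ is large and $\lambda_1$ is small. We also take $M\ge\sup G^2$ on a neighborhood of $0$.

Let $y_j=g_j-g_{j-1}$. Then $y_j=f'(u_j)\delta_j+O(D+d^2)$ and $\Delta y_j=O(D+d^2)$. Omitting terms that are $O(D^2+d^4)$, we find
$$\begin{aligned}
e_j(u^+)-e_j(u)&=-G'f'\delta_j^3-2G\,\delta_j\,\Delta y_j\\
&\equiv-G'f'\delta_j^3+2y_{j+1}\,\Delta\big(G(u)\delta\big)_j\\
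&=G'f'\delta_j^3+Gf'\,\Delta(\delta^2)_j\\
&\equiv\big(G'f'-(Gf')'\big)\delta_j^3=-Gf''\delta_j^3,
\end{aligned}$$
where the coefficients are evaluated at $u_j$. Together with (3.3), this gives
$$r_j+e_j(u^+)-e_j(u)\equiv\beta(u_j)\delta_j^2+R_j,\qquad R_j=O(D^2+d^4).\tag{3.4}$$

Expand $R_j$ in the differences. Its quadratic part $\mathcal Q_{u_j}$ is $O(D^2)$, so it is a quadratic form in the second differences. Its cubic part vanishes on affine sequences, so it is $O(d^2D)$. Freezing the coefficients at $0$, we get
$$R_j=\mathcal Q_0+O(bD^2+d^2D+d^4).\tag{3.5}$$

**Step 3: the quadratic part.** Insert $u=\bar u+\epsilon\varphi$ in (3.4), with $\varphi$ finitely supported, and sum over $j$. Use (2.3) with $v=\bar u$, and compare the terms of order $\epsilon^2$. With $z=e^{i\xi}-1$, this shows that the form $\beta(\bar u)\delta_j^2+\mathcal Q_{\bar u}$ has the Fourier symbol
$$\big(\tfrac12+G(\bar u)|z|^2+M|z|^4\big)\big(|\rho(\xi;\bar u)|^2-1\big).\tag{3.6}$$
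The first factor is at least $1/4$. By (A₂), the symbol is at most $-c|z|^4$. Letting $\xi\to0$ shows that $\beta\le0$ near $0$. If $\beta(0)<0$, the symbol at $\bar u=0$ is even at most $-c|z|^2$.

Whether $\beta(0)<0$ or $\beta(0)=0$, we can therefore fix a small $\theta>0$ such that the form
$$\mathcal Q^\sharp=(1-\theta)\beta(0)\delta_j^2+\mathcal Q_0$$
has symbol at most $-c|z|^4$. For small $b$ we also have $\beta(u_j)\le(1-\theta)\beta(0)$.

Two constant-coefficient quadratic forms in the differences are equivalent if they have the same symbol. By the Fejér–Riesz theorem, a form with nonnegative symbol is thus equivalent to a square. Hence $\mathcal Q^\sharp\preceq-c(\Delta\delta_j)^2$.

**Step 4: the remainder.** We have $d^4\le C(\delta_j^4+b^2D^2)$ and
$$\delta_j^4\equiv-u_{j+1}\,\Delta(\delta^3)_j\le Cb\,d^2D\le Cb\,(\delta_j^4+D^2).$$
For small $b$, it follows that $d^4\preceq CbD^2$. The error in (3.5) is at most $C(b+\theta')D^2+C_{\theta'}d^4$ for any $\theta'>0$, and $D^2\preceq C(\Delta\delta_j)^2$. Choosing first $\theta'$ and then $b$ small proves (3.1). ∎

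**Proposition 3.2.** *Assumptions* (A₁) *and* (B) *imply* (E), *with $e=0$ and $\mathcal D_j=|\delta_j|^3$.*

*Proof.* Set $y_j=\Delta f(u)_j$ and $a_j=f'((u_j+u_{j+1})/2)$. Since $f'(0)=0$, we have $a_j=O(b)$ and $y_j=O(bd)$. Also $a_j\delta_j=y_j+O(d^3)$. Now
$$g_j-g_{j-1}=\tfrac12(y_j+y_{j-1})-\tfrac12a_j(y_j-y_{j-1})+O(d^2),$$
and $a_j(y_j^2-y_{j-1}^2)\equiv O(bd^3)$. Therefore
$$\tfrac12(g_j-g_{j-1})^2\equiv\tfrac12y_j^2-\tfrac18(1-a_j^2)(y_j-y_{j-1})^2+O(bd^3).$$
The error formula for the trapezoidal rule gives
$$g_j\delta_j-\Delta F(u)_j=\tfrac1{12}f''(0)\delta_j^3-\tfrac12y_j^2-k|\delta_j|^3+O(bd^3).$$
Adding these, we obtain $r_j\preceq-\big(k-\tfrac1{12}f''(0)-Cb\big)|\delta_j|^3$. Take $b$ small. ∎

**Standing assumptions.** For the rest of this section we assume (E), and we consider a solution of the scheme such that
$$|u_j^0|\le A\le b/4,\qquad|u_j^n|\le b\quad\text{for all }j\text{ and all }n\le N.$$
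The constants $c,C>0$ are independent of $A$, $N$, $v$ and the solution.

For $|v|\le b$, put $\eta_j=\frac12w_j^2+e_j$ and $\tilde g_j=g_j-f(v)$. By (2.3), (2.4) and (3.1), there is a flux $\psi$ such that
$$\eta_j^{n+1}-\eta_j^n+\psi_j^n-\psi_{j-1}^n\le-c_0\mathcal D_j^n,\qquad\psi_j=Q(u_j,v)+w_j\mathcal L_j+O(d_j^2).\tag{3.7}$$
In particular, $|\eta|+|\psi|\le C\bar w^2$.

Since the scheme is conservative, there is a primitive $U$ with
$$U_j^n-U_{j-1}^n=u_j^n,\qquad U_j^{n+1}=U_j^n-g_j^n.$$
Let $U(x,n)$ be its piecewise linear extension in $x$, and set
$$W(x,n)=U(x,n)-vx+f(v)n.$$
Then $W_j^n-W_{j-1}^n=w_j^n$ and $W_j^{n+1}-W_j^n=-\tilde g_j^n$. We are free to add a constant to $W$.

**Lemma 3.3.** *Let $\omega$ be a positive summable sequence, and suppose $|\Delta\log\omega_i|\le\gamma_j\le C$ for $i$ in the window around $j$. For $m\in\{0,1\}$ and $\epsilon>0$,*
$$\sum\omega\,\bar w^md^2\le C\sum\omega\Big(\frac{\mathcal D}\epsilon+\epsilon\,\bar w^{2m+2}+\epsilon^2\bar w^{3m}+\gamma\,\bar w^{m+2}\Big).\tag{3.8}$$

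*Proof.* If $\mathcal D=|\delta|^3$, use $\bar w^md^2\le d^3/\epsilon+\epsilon^2\bar w^{3m}$.

Suppose $\mathcal D=(\Delta\delta)^2$. We have $d_j\le|\delta_j|+CD_j$ and $\bar w_j\le C(|w_j|+|w_{j+1}|+D_j)$. Hence
$$\bar w_j^md_j^2\le C\,\Delta(|w|^mw)_j\,\delta_j+C\bar w_j^{m+1}D_j.$$
After summation by parts, the left side of (3.8) is at most $C\sum\omega\,\bar w^{m+1}(D+\gamma\bar w)$. Young's inequality completes the proof. ∎

The next lemma says that $W$ can hardly increase along lines of speed $a=f'(v)$.

**Lemma 3.4.** *If $0\le n_0\le n_1\le N$ and $\tau=n_1-n_0$, then for every $x\in\mathbb R$,*
$$W(x+a\tau,n_1)\le W(x,n_0)+C\log(2+\tau).$$

*Proof.* We may take $n_0=0$. Let $\Phi$ be the distribution function of the probability density proportional to $(1+\xi^2)^{-2}$. For a large constant $L$, put
$$\ell_n=\big(L^2+\min(n,\tau-n)\big)^{1/2},\qquad\xi_j^n=\frac{j-x-an}{\ell_n},\qquad\Phi_j^n=\Phi(\xi_j^n),\qquad\omega_j^n=\Delta\Phi_j^n.$$
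Then $\sum\omega=1$, $\sum\omega\,\xi^2\le C$ and $|\ell_{n+1}-\ell_n|\le1/\ell_n$. Writing $\ell=\ell_n$, we also have
$$|\Delta\log\omega^n|+\Big|\frac{\omega^{n+1}}{\omega^n}-1\Big|\le\frac C\ell,\qquad\Phi_j^{n+1}-\Phi_j^n=-a\,\omega_j^n+O\Big(\omega_j^n\,\frac{1+|\xi_j^n|}\ell\Big).$$
These constants are independent of $L$.

Let $\mu^n=\sum\omega^nW^n$ and $K^n=\sum\omega^n\eta^n$. Summation by parts gives
$$\begin{aligned}
\mu^{n+1}-\mu^n&=-\sum(\Phi^{n+1}-\Phi^n)\,w-\sum\omega^{n+1}\tilde g\\
&=-\sum\omega\,(\tilde g-aw)+O\Big(\frac1\ell\sum\omega\,(1+|\xi|)\bar w\Big).
\end{aligned}$$
By convexity, $f(u)-f(v)-aw\ge cw^2$. Using (2.2), Lemma 2.2 with $m=0$, and the Cauchy–Schwarz inequality, we get
$$\mu^{n+1}-\mu^n\le-c\sum\omega w^2+C\sum\omega d^2+C\ell^{-2}.$$
Apply (3.8) with $m=0$ and $\epsilon=M/\ell$, where $M\ge1$:
$$\mu^{n+1}-\mu^n\le-\Big(c-\frac{CM}L\Big)\sum\omega w^2+\frac{C\ell}M\sum\omega\mathcal D+\frac{CM^2}{\ell^2}.$$
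On the other hand, (3.7) gives
$$\ell_{n+1}K^{n+1}-\ell_nK^n\le-c\,\ell\sum\omega\mathcal D+C\sum\omega w^2.$$

Choose $\theta>0$ small, then $M$ large, and then $L$ large. The quantity $\mu^n+\theta\ell_nK^n$ then increases by at most $C\ell_n^{-2}$ at each step, and $\sum_n\ell_n^{-2}\le C\log(2+\tau)$. At $n=0$ and $n=\tau$ we have $\ell_n=L$, so this quantity differs from $W(x+an,n)$ by at most a constant. ∎

We now come to the main weighted estimate. Let $\vartheta\in C^2(\mathbb R)$ satisfy $|\vartheta'|\le\lambda_1/2$ and $|\vartheta''|\le C$. For $0<\lambda\le\lambda_0$, define
$$\omega_j^n=\exp\big(-\lambda W_j^n+\vartheta(j-an)\big),\qquad Z^n=\sum_j\omega_j^n,\qquad K^n=\sum_j\omega_j^n\eta_j^n.$$
In both applications $\omega^n$ will be summable. We require $2b\lambda_0\le\lambda_1/4$, so that (3.2) applies. Together with the Cauchy–Schwarz inequality, it gives
$$\tfrac14\sum\omega w^2\le K\le C\sum\omega w^2,\qquad\sum\omega w^4\ge c\,\frac{K^2}Z.\tag{3.9}$$
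Let $\kappa_j$ be the supremum of $|\vartheta'|+|\vartheta''|^{1/2}$ over a sufficiently wide fixed window around $j-an$.

**Lemma 3.5.** *If $\lambda_0$ is small enough, then for $n<N$,*
$$Z^{n+1}-Z^n\le C\lambda K^n+C\sum\omega\kappa^2,\tag{3.10}$$
$$K^{n+1}-K^n\le\sum\omega\Big(-c\mathcal D-c\lambda w^4+C\lambda^9+C\kappa(\bar w^3+d^2)+C\kappa^2\bar w^2\Big).\tag{3.11}$$

*Proof.* Put $\gamma_j=\lambda\bar w_j+\kappa_j$ and $\vartheta_j'=\vartheta'(j-an)$. Taylor's formula gives
$$\begin{aligned}
\omega_j^{n+1}-\omega_j^n&=\omega_j^n\big(\lambda\tilde g_j-a\vartheta_j'+O(\gamma_j^2)\big),\\
\Delta\omega_j^{n}&=\omega_j^n\big(-\lambda w_{j+1}^{n}+\vartheta_j'+O(\gamma_j^2)\big),\\
\Delta\omega_j^{n+1}&=\omega_j^n\big(-\lambda w_{j+1}^{n+1}+\vartheta_j'+O(\gamma_j^2)\big).
\end{aligned}$$
Add $a$ times the second line to the first, and sum over $j$. Since $\sum\Delta\omega^n=0$,
$$Z^{n+1}-Z^n=\lambda\sum\omega_j(\tilde g_j-aw_{j+1})+O\Big(\sum\omega\gamma^2\Big).$$
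Here $\tilde g_j-aw_{j+1}=\mathcal L_j+O(\bar w_j^2)$. Lemma 2.2 and (3.9) now give (3.10).

Next, multiply (3.7) by $\omega_j^{n+1}$ and sum by parts:
$$K^{n+1}-K^n\le\sum\omega_j\Big(\lambda\big(\tilde g_j\eta_j-w_{j+1}^{n+1}\psi_j\big)+\vartheta_j'(\psi_j-a\eta_j)-c\mathcal D_j+C\gamma_j^2\bar w_j^2\Big).$$
We have $w_{j+1}^{n+1}=w_j+\mathcal L_j+O(d_j^2)$. Moreover $Q(u,v)=w^2\int_0^1sf'(v+sw)\,ds$. By (2.2) and (3.7), therefore,
$$\begin{aligned}
\tilde g_j\eta_j-w_{j+1}^{n+1}\psi_j&=-\Gamma(u_j,v)+w_j^2\mathcal L_j+O(\bar w_jd_j^2),\\
\psi_j-a\eta_j&=w_j\mathcal L_j+O(|w_j|^3+d_j^2).
\end{aligned}$$
Apply Lemma 2.2 with $(m,\pi)=(2,\omega)$ and with $(m,\pi)=(1,\omega\vartheta')$, and use (2.1). This yields
$$K^{n+1}-K^n\le\sum\omega\Big(-c\mathcal D-c\lambda w^4+C\lambda\bar wd^2+C\lambda^2\bar w^4+C\kappa(\bar w^3+d^2)+C\kappa^2\bar w^2\Big).$$
By (3.8) with $m=1$ and $\epsilon=M\lambda$, where $M\ge1$,
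$$\lambda\sum\omega\,\bar wd^2\le C\sum\omega\Big(\frac{\mathcal D}M+M\lambda^2\bar w^4+M^2\lambda^3\bar w^3+\kappa\bar w^3\Big).$$
Also $\lambda^3\bar w^3\le\theta\lambda\bar w^4+C_\theta\lambda^9$ for any $\theta>0$. Choosing $M$ large, and then $\theta$ and $\lambda_0$ small, gives (3.11). ∎

**Lemma 3.6** (Approximate minimum principle). *Consider the region*
$$x_1\le x-an\le x_2,\qquad n_0\le n\le n_1,$$
*where $0\le n_0\le n_1\le N$. Suppose that $x_2-x_1\le P$ and $n_1-n_0\le P$, with $P\ge2$. If $W\ge0$ on the two sides and on the bottom of the region, then $W\ge-CP^{1/4}$ throughout it.*

*Proof.* Take $\vartheta=0$ on $[x_1,x_2]$ and $\vartheta\le C-\frac{\lambda_1}2\operatorname{dist}(\cdot,[x_1,x_2])$ elsewhere. The function $W$ is $2b$-Lipschitz in $x$ and is nonnegative on the sides. So $\omega$ is bounded near the sides and decays exponentially outside the region, at a rate independent of $\lambda$. Thus $Z^{n_0}\le CP$, and the sum of $\omega_j^n$ over the indices with $\kappa_j\ne0$ is bounded. By (3.9)–(3.11),
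$$Z^{n+1}-Z^n\le C\lambda K^n+C,\qquad K^{n+1}-K^n\le-c\lambda\frac{(K^n)^2}{Z^n}+C\lambda^9Z^n+C.$$
Let $t_n=n-n_0$ and $Y^n=Z^n+\lambda t_nK^n$, so that $Y^n\ge Z^n$. Then
$$\begin{aligned}
Y^{n+1}-Y^n&\le C\lambda K^n-c\lambda^2t_{n+1}\frac{(K^n)^2}{Z^n}+C\lambda^{10}PZ^n+CP\\
&\le C\Big(\frac1{t_{n+1}}+\lambda^{10}P\Big)Y^n+CP.
\end{aligned}$$
Choose $\lambda=\lambda_0P^{-1/5}$. Gronwall's lemma gives $Z^n\le Y^n\le P^C$. Inside the region, therefore,
$$-W\le C\lambda^{-1}\log P\le CP^{1/4}.\qquad∎$$

Lemmas 3.4 and 3.6 together yield a maximum principle for averages of $u$ over long intervals.

**Proposition 3.7.** *For $0<s\le b/4$, $n\le N$ and $x,y\in\mathbb R$,*
$$|U(x,n)-U(y,n)|\le(A+s)|x-y|+Cs^{-2/3}.\tag{3.12}$$

*Proof.* Let $H(s)$ be the smallest number $\ge1$ that can replace $Cs^{-2/3}$ in (3.12). Since $U(\cdot,0)$ is $A$-Lipschitz, $H(s)\le1+CN$. We claim that
$$H(2s)\le C\big(H(s)/s^2\big)^{1/4}\qquad\text{for }0<s\le b/8.\tag{3.13}$$
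Granting this, the finite number $H_*=\sup_{s\le b/4}s^{2/3}H(s)$ satisfies $H_*\le CH_*^{1/4}$. Hence $H_*\le C$, which proves the proposition.

To prove (3.13), write $H=H(s)$ and take $v=A+2s$. By the definition of $H$,
$$W(x,n)-W(y,n)\le H-s(x-y)\qquad\text{for }y\le x,\ n\le N.\tag{3.14}$$
Fix $n_1\le N$ and $y<x$, and normalize $W$ so that $W(x,n_1)=0$. We must bound $W(y,n_1)$ from below, so we may assume it is negative.

Let $x'=x-H/s$. By (3.14), $W(x',n_1)\ge0$ and $x'<y<x$. For a large constant $M$, set
$$P=MH/s^2,\qquad\tau=\min(n_1,\lfloor P\rfloor),\qquad n_0=n_1-\tau.$$
Consider the region between the backward lines of speed $a$ through $(x',n_1)$ and $(x,n_1)$, down to time $n_0$. By Lemma 3.4, $W\ge-C\log P$ on both sides.

We show that the same bound holds on the bottom. Let $z\le x-a\tau$.

- If $n_0=0$, then $W(\cdot,0)$ is nonincreasing because $v\ge A$. So $W(z,0)\ge W(x-a\tau,0)\ge-C\log P$.

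- If $n_0>0$, then $\tau\ge P/2$. Let $v'=v-\theta s$ with $\theta\in(0,1)$, and let $x^*=x-f'(v')\tau$. Strict convexity gives $x^*-z\ge c\theta s\tau$. Lemma 3.4 for the state $v'$, rewritten in terms of $W$, gives
$$0=W(x,n_1)\le W(x^*,n_0)+C\log P+\tau\big(f(v)-f(v')-f'(v')(v-v')\big).$$
Combining this with (3.14),
$$W(z,n_0)\ge-C\log P+(c\theta-C\theta^2)s^2\tau-H.$$
Choose $\theta$ small and then $M$ large. The last two terms then have a nonnegative sum.

Lemma 3.6 now gives $W(y,n_1)\ge-CP^{1/4}$, that is,
$$U(x,n_1)-U(y,n_1)\le(A+2s)(x-y)+C(H/s^2)^{1/4}.$$
The bound for $U(y,n_1)-U(x,n_1)$ is the mirror image of this one. Take $v=-A-2s$, draw the two sides through $y$ and $y+H/s$, and use $v'=v+\theta s$. This proves (3.13). ∎

**Proposition 3.8.** *If $A$ is small enough, then $|u_j^n|\le CA^{1/6}$ for all $j$ and all $n\le N$.*

*Proof.* Assume $A>0$, and fix $(j_1,n_1)$ with $n_1\le N$. Take $v=0$, and normalize $W$ so that $W(j_1,n_1)=0$. Put $x_1=j_1-an_1$ and
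$$\lambda=A^{2/3},\qquad\kappa=4\lambda A,\qquad\tau=\lceil1/(\lambda A^2)\rceil,\qquad\vartheta(x)=-\sqrt{1+\kappa^2(x-x_1)^2}.$$
Then $\kappa_j\le2\kappa$.

Let $\max(0,n_1-\tau)\le n\le n_1$. By Lemma 3.4 and by (3.12) with $s=A$,
$$W(j,n)\ge-C\log(2+\tau)-CA^{-2/3}-2A|j-an-x_1|.$$
Hence $\omega_j^n\le Ce^{-\kappa|j-an-x_1|/2}$, and so $Z^n\le C/\kappa$.

In (3.11), estimate $\kappa\sum\omega d^2$ by (3.8) with $m=0$ and $\epsilon=M\kappa$. For large $M$, the resulting multiple of $\mathcal D$ is absorbed. Young's inequality gives
$$\kappa\bar w^3+\kappa^2\bar w^2\le\theta\lambda\bar w^4+C_\theta\kappa^4\lambda^{-3}.$$
Since $\lambda^9+\kappa^3+\kappa^4\lambda^{-3}\le C\lambda A^4$, we conclude that
$$K^{n+1}-K^n\le-c\lambda\sum\omega w^4+C\lambda A^4Z^n.$$
By (3.9), the nonnegative sequence $y^n=\kappa K^n$ satisfies
$$y^{n+1}-y^n\le-c\lambda(y^n)^2+C\lambda A^4.\tag{3.15}$$

Let $C_*$ be a large constant. If $y^n\le C_*A^2$ at some time in our interval, then (3.15) keeps $y^n\le2C_*A^2$ afterwards. This case occurs when $n_1\le\tau$, because $y^0\le CA^2$. In the remaining case, $1/y^{n+1}\ge1/y^n+c\lambda$ for $\tau$ consecutive steps, so $y^{n_1}\le1/(c\lambda\tau)$. In both cases $y^{n_1}\le CA^2$.

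Finally, $\omega_{j_1}^{n_1}=e^{-1}$, and (3.9) gives
$$|u_{j_1}^{n_1}|^2\le CK^{n_1}\le CA^2/\kappa\le CA^{1/3}.\qquad∎$$

## 4. Convergence Results

We state the results in the original variables.

**Theorem 4.1.** *Assume* (A₁) *and* (A₂). *There are constants $A_0,C>0$, depending only on $f$, $g$, $\sigma$ and $u_*$, with the following property. If $\|u_0-u_*\|_{L^\infty}\le A\le A_0$, then for every $h>0$,*
$$\sup_{j\in\mathbb Z,\ n\ge0}|u_j^n-u_*|\le CA^{1/6}.\tag{4.1}$$
*As $h\to0$, the whole family $u^h$ converges to the entropy solution of* (1.1) *in $L^q_{loc}(\mathbb R\times[0,\infty))$ for every $q<\infty$.*

*In particular, this holds for the Lax–Wendroff, Richtmyer and MacCormack schemes whenever $f''(u_*)\neq0$ and $0<\sigma|f'(u_*)|<1$.*

**Theorem 4.2.** *The same conclusions hold under* (A₁) *and* (B).

*In particular, let $f(u)=u^2/2$ and $k>1/12$. There is $\nu_0=\nu_0(k)>0$ such that, for every $u_0\in L^\infty(\mathbb R)$ and every $\sigma$ with $\sigma\|u_0\|_{L^\infty}\le\nu_0$, the Lax–Wendroff scheme with pseudo-viscosity is bounded uniformly in $h$ and in time, and converges to the entropy solution.*

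The statement for Burgers' equation follows from the first part with $u_*=0$, because $\sigma u_j^n$ solves the same scheme with mesh ratio $1$ and the same $k$. By Propositions 3.1 and 3.2, both theorems are therefore consequences of the next one.

**Theorem 4.3.** *The conclusions of Theorem 4.1 hold for every scheme* (1.2) *that has Property* (E).

*Proof.* We use the normalization of Section 2.

**Uniform bound.** Suppose $|u^n_j|\le b$ for all $j$ and all $n\le N$. Proposition 3.8 gives $|u_j^n|\le CA^{1/6}$ for $n\le N$. Since $g$ is Lipschitz, $|u_j^{N+1}|\le C'A^{1/6}$, and this is at most $b$ if $A_0$ is small. Induction on $N$ proves (4.1).

**The differences vanish in the mean.** Take $v=0$ in (3.7). Multiply by $\omega_j=e^{-h|j|}$ and sum over $j$ and over $nh\le T$. Since $\eta$ and $\psi$ are bounded,
$$h\sum_{nh\le T}\sum_j\omega_j\mathcal D_j^n\le C_T.$$
Lemma 3.3 with $m=0$ and $\epsilon=h^{1/2}$ then gives
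$$h^2\sum_{nh\le T}\sum_j\omega_j(d_j^n)^2\le C_Th^{1/2}.\tag{4.2}$$

Let $g^h,\eta^h,\psi^h$ be the piecewise constant extensions of $g_j^n,\eta_j^n,\psi_j^n$. Let $\hat u,\hat\eta$ be the averages of $u^h,\eta^h$ over the time interval $[t,t+h]$. Let $\hat g,\hat\psi$ be the averages of $g^h,\psi^h$ over the space interval $[x-h,x]$. The scheme and (3.7) become
$$\partial_t\hat u+\partial_x\hat g=0,\qquad\partial_t\hat\eta+\partial_x\hat\psi\le0.\tag{4.3}$$
All these functions are uniformly bounded. By (4.2),
$$(\hat u,\hat g,\hat\eta,\hat\psi)-\big(u^h,\ f(u^h),\ \tfrac12(u^h)^2,\ Q(u^h,0)\big)\to0\qquad\text{in }L^2_{loc}.$$

**Compactness.** The distributions $\partial_t\hat\eta+\partial_x\hat\psi$ are nonpositive and bounded in $W^{-1,\infty}$. By Murat's lemma [17], they are precompact in $H^{-1}_{loc}$.

Let $\nu_{x,t}$ be a Young measure associated with a subsequence of $u^h$. The div-curl lemma [24], applied to the two fields in (4.3), gives
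$$\iint\Gamma(u,v)\,d\nu_{x,t}(u)\,d\nu_{x,t}(v)=0\qquad\text{for almost every }(x,t).$$
By (2.1), $\nu_{x,t}$ is a Dirac mass. The subsequence therefore converges strongly to a bounded function $u$.

**Identification of the limit.** Passing to the limit in (4.3), we see that $u$ is a weak solution and satisfies the entropy inequality for $u^2/2$. By Theorem 2.1, it satisfies all the entropy inequalities.

It remains to check the initial condition. We have $u^h(\cdot,0)\to u_0$ in $L^2_{loc}$, and hence $\eta^h(\cdot,0)\to u_0^2/2$ in $L^1_{loc}$. So (4.3) also passes to the limit for test functions that do not vanish at $t=0$. It follows that $u(\cdot,t)\rightharpoonup u_0$ essentially as $t\to0$, and that
$$\operatorname*{ess\,lim\,sup}_{t\to0}\int\varphi\,u(x,t)^2\,dx\le\int\varphi\,u_0^2\,dx\qquad\text{for }0\le\varphi\in C_c^\infty(\mathbb R).$$
The initial datum is thus attained strongly in $L^2_{loc}$, and $u$ is the entropy solution of (1.1). Since that solution is unique, the whole family converges. ∎

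We close with two comments on the hypotheses. The condition $f''(u_*)\neq0$ cannot be dropped from (4.1), by Thomée's result for linear fluxes. For the unmodified scheme, some restriction on the range of the data is also necessary, by the example of Harten, Hyman and Lax. The proof gives no explicit value of $A_0$. It does not cover data of large oscillation that avoid the sonic point, or schemes whose dissipation is of order higher than four.
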